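# Stochastic bistable fronts for all time

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study fronts in one-dimensional neural field and reaction–diffusion equations with two stable states and translation-invariant multiplicative noise. The existing theory requires small noise and stops at a finite exit time. We fix the noise strength and let $t\to\infty$. At every noise strength we prove stability in mean, uniformly in time. Whenever one state invades the other at a linear rate, we prove that the front converges in law to a unique random travelling wave, has a deterministic speed and nondegenerate Brownian fluctuations, and synchronizes with every other front driven by the same noise. Invasion holds for all sufficiently small noise if the deterministic front moves. In that case the formally predicted diffusion constant is the leading term of the true one.

## 1. Introduction

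Consider the Itô equation
$$du=[\mathcal Du+f(u)]\,dt+\sigma g(u)\,dW,\qquad x\in\mathbb R,\quad 0\le u\le 1, \tag{1}$$
where $\mathbb E\,W_s(x)W_t(y)=(s\wedge t)\,q(x-y)$ and either
$$\text{(NF)}\quad \mathcal Du=w*F(u)-F(u)\qquad\text{or}\qquad\text{(RD)}\quad\mathcal Du=u_{xx}.$$
Case (NF) with $f(u)=F(u)-u$ is Amari's neural field, with its stable states normalized to $0$ and $1$. Case (RD) contains the stochastic Nagumo equation.

Bressloff and Webber [1] predicted that a noisy neural front keeps a statistically steady shape while its position diffuses. Lang [2] justified this picture to each order in the noise on a fixed time interval, for additive trace-class noise, and left larger time scales open.

On an infinite horizon the noise should be translation invariant, since a moving front outruns trace-class noise. It should also vanish at the stable states, so that solutions remain fronts. This is the model (1), as used by Hamster and Hupkes [5].

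### Previous results

- Phase tracking on finite time intervals is developed in [2–5].
- Hamster–Hupkes [6] and MacLaurin [7] prove stability up to times exponentially long in $1/\sigma$.
- Van den Bosch, Hamster and Hupkes [8] define and expand corrections to speed and shape in a conditional, metastable sense.
- Kuehn and van Winden [9] prove synchronization of pulses under spatially periodic noise, as $\sigma\to0$, on intermediate time scales.
- Etheridge, Forien, Hughes and Penington [10] obtain a Brownian limit for fully pushed fronts with Wright–Fisher noise, as $\sigma\to0$, at times of order $\sigma^{-2}$.

At fixed $\sigma$, the noise eventually creates droplets of one phase inside the other, and these descriptions stop. The infinite-time results I know concern special noises. Tribe and Woodward [11] treat spatially constant noise, which preserves monotone profiles. Wright–Fisher noise, which keeps the interface compact, is treated in [12–14]. Equation (1) has neither property. To my knowledge, even the existence of an asymptotic speed for (1) at a fixed small $\sigma$ was open.

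### Results

We assume the following throughout.

- $f,g,F$ are smooth on $[0,1]$. Both $f$ and $g$ vanish at $0$ and $1$, $f'(0)<0$, $f'(1)<0$, and $g>0$ on $(0,1)$.
- $q$ is a continuous covariance with $q\ge0$, $q(0)=1$ and $q(x)\to0$ as $|x|\to\infty$.
- In case (NF), $F(0)=0$, $F(1)=1$, $F'>0$ and $(F-f)'>0$. The kernel $w$ is an even continuous probability density with $0<w(x)\le Ce^{-\lambda_0|x|}$ for some $\lambda_0>0$.

Let $H=\mathbf 1_{(-\infty,0]}$, and let $H_t$ be the solution started from $H$. Put $\|\phi\|_\mu=\int|\phi|e^{\mu|x|}dx$. Numerical subscripts denote $L^p$ norms. A *front* is a measurable $u:\mathbb R\to[0,1]$ with $\|u-H\|_\mu<\infty$ for some $\mu>0$. Position and shape are defined by
$$M(u)=\int(u-H)\,dx,\qquad X_t=M(u_t),\qquad U_t=u_t(\cdot+X_t).$$
Solutions are driven by the same noise unless stated otherwise.

**Theorem 1 (stability for all time).** Let $\sigma>0$ be arbitrary. For every small $\mu>0$ and every $A$ there is $C$ such that
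$$\sup_{t\ge0}\mathbb E\|u_t-v_t\|_1\le C\|u_0-v_0\|_\mu^{1/4}\qquad\text{whenever }\|u_0-H\|_\mu,\ \|v_0-H\|_\mu\le A.$$

We say that *the state $1$ invades* if, for some $c_0>0$,
$$\int_{-\infty}^{c_0t}(1-H_t)\,dx\to0\quad\text{in probability as }t\to\infty. \tag{I}$$
Invasion by $0$ reduces to this case under the mirror symmetry $u(x)\mapsto1-u(-x)$, which preserves our assumptions.

**Theorem 2 (the random travelling wave).** Let $\sigma>0$ be arbitrary and assume (I). There are $c_\sigma>0$, $D_\sigma\in(0,\infty)$ and a law $\pi_\sigma$ on centred fronts such that the following hold for every initial front.

(a) For some $\mu>0$ and all $k$, $\ \sup_t\mathbb E\log^k(1+\|U_t-H\|_\mu)<\infty$.

(b) $X_t/t\to c_\sigma$ almost surely, and $\sup_t|\mathbb EX_t-c_\sigma t|<\infty$.

(c) $\operatorname{Var}(X_t)/t\to D_\sigma$, and $n^{-1/2}(X_{nt}-c_\sigma nt)_{t\ge0}$ converges in law in $C[0,\infty)$ to a Brownian motion with variance parameter $D_\sigma$.

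(d) $\|u_t-v_t\|_1\to0$ in probability, for every other initial front $v_0$.

(e) $U_t$ converges in law in $H+L^1$ to $\pi_\sigma$, which is the only invariant law of the shape process carried by fronts.

Conversely, (a) and (b) with $c_\sigma>0$ immediately imply (I). So (I) is necessary and sufficient for these conclusions.

For the next theorem consider (RD), or Amari's equation with $w|_{[0,\infty)}\in C^1$ and $|w'|\le Cw$ as in [2]. Suppose that $f$ has exactly one zero in $(0,1)$ and that $f'>0$ there. For $\sigma=0$ there is then a travelling wave $\Phi(x-ct)$ from $1$ to $0$ with $\Phi'<0$ [15, 16]. Normalize it by $M(\Phi)=0$.

Let $\mathcal A$ be the linearization at $\Phi$ in the moving frame. There is a positive $\psi\in H^1$ with $\mathcal A^*\psi=0$ and $\langle\psi,\Phi'\rangle=-1$. For Amari's equation this is [2, Prop. 2.2]; for (RD), $\psi$ is a multiple of $e^{cx}\Phi'$. Let $Q(v)$ be $\langle\psi,w*(F''(\Phi)v^2)\rangle$ or $\langle\psi,f''(\Phi)v^2\rangle$ respectively, and put
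$$Z_t=\int_0^te^{(t-s)\mathcal A}g(\Phi)\,dW_s,\qquad D_0=\big\langle\psi g(\Phi),\,q*(\psi g(\Phi))\big\rangle,$$
$$c_2=\tfrac12\lim_{t\to\infty}\mathbb E\,Q(Z_t)-\tfrac12D_0\langle\psi,\Phi''\rangle .$$

**Theorem 3 (small noise).** If $c>0$, then (I) holds for all sufficiently small $\sigma>0$. As $\sigma\to0$,
$$\pi_\sigma\Rightarrow\delta_\Phi,\qquad c_\sigma=c+c_2\sigma^2+o(\sigma^2),\qquad D_\sigma=D_0\sigma^2+o(\sigma^2).$$
For $u_0=\Phi$ we also have $\sup_t|\mathbb EX_t-c_\sigma t|\le C\log(1/\sigma)$.

Coefficients of this form are known from formal and finite-time expansions [1, 2, 5, 8]. What is new is that they describe the true limit $t\to\infty$, with no stopping or conditioning. Theorem 2 also applies to strong noise.

**Corollary 4.** In case (RD), let $f=u(1-u)(u-a)$ with $0<a<\frac12$, $g=u(1-u)$, and $q=q_1(\cdot/\ell)$, where $q_1$ satisfies our assumptions. For every $\sigma>0$, (I) holds for all sufficiently large $\ell$.

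When neither state invades, as for a symmetric standing front, only Theorem 1 applies. No rate of convergence is claimed in (d) or (e).

**Method.** Theorems 1 and 2 use neither a deterministic wave nor a spectral gap. The main idea is to replace the moving shift in the Fife–McLeod supersolution [15] by a decaying Girsanov drift, in the spirit of asymptotic coupling [17]. Tightness comes from droplets born at the leading edge, which resemble Kuczek's break points [18]. We then construct a monotone martingale phase, using Gordin's idea of martingale approximation [19]. Section 6 adapts Chen's squeezing method [20].

## 2. Finite-time estimates

Fix $\kappa,\delta>0$ such that $f'\le-5\kappa$ on $[0,2\delta]\cup[1-2\delta,1]$ and, in case (NF), $(F-f)'\ge7\kappa$. In case (RD), let $w=\frac12e^{-|x|}$ be an auxiliary kernel. Fix a small $\mu>0$, which may be decreased at any point. The constants $C$ in Section 2 and in Lemma 7 are uniform for $\sigma\le1$.

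A *weight* is a positive function with $|\rho'|\le2\mu\rho$ and $|\rho''|\le4\mu^2\rho$. Every weight satisfies $w*\rho\le(1+O(\mu))\rho$.

Extend $f,g,F$ to smooth Lipschitz functions on $\mathbb R$ with bounded derivatives and $F$ nondecreasing. Multiplication by $\phi$ maps the reproducing kernel space of $q$ into $L^2(\rho\,dx)$ with Hilbert–Schmidt norm $\|\phi\|_{L^2(\rho)}$. The standard Lipschitz theory [21, Ch. 7] therefore gives a unique strong Markov solution in $L^2(\operatorname{sech}(\mu x)dx)$. The dynamics is invariant in law under translations and reflection.

We write $\operatorname{drift}Y\le A$ if $Y_t-\int_0^tA_s\,ds$ is a local supermartingale. Itô's formula is applied first with integrable weights and then extended by truncation.

**Lemma 5.** Let $u$ solve (1), and let $v$ solve (1) with an extra bounded drift $b\ge0$. Suppose both take values in $[0,1]$, and put $z=(u-v)_+$. There is $p\in(1,2]$ such that, for every weight with $\int\rho z_0<\infty$,
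$$\operatorname{drift}\int\rho z\le\int\rho\mathbf 1_{z>0}\,[f(u)-f(v)-b]+\kappa\int\rho z, \tag{2}$$
$$\operatorname{drift}\int\rho z^p\le-5\kappa\int\rho z^p+C\int\rho\,(w*z)^p. \tag{3}$$

*Proof.* For (2), apply Itô's formula to smooth convex approximations of the positive part. The second-order term vanishes in the limit because $g$ is Lipschitz. The operator $\mathcal D$ contributes at most $\int\rho''z$ or $\int(w*\rho-\rho)(F(u)-F(v))_+$. Both are at most $\kappa\int\rho z$ for small $\mu$.

For (3) in case (NF), the drift of $z^p$ is pointwise at most
$$Cz^{p-1}\,w*z-7\kappa z^p+C(p-1)\sigma^2z^p.$$
Take $p$ close to $1$ and use Young's inequality.

In case (RD), take $p=2$. The drift is at most $-2\int\rho z_x^2+C\int\rho z^2$. On an interval $J$ of small length $h$ we have $\int_Jz^2\le h^2\int_Jz_x^2+h^{-1}(\int_Jz)^2$, and $\int_Jz\le C\,w*z$ on $J$. Summing over such intervals gives (3). ∎

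The computation for (2) gives the comparison principle, including invariance of $[0,1]$. For two solutions of (1) it also gives
$$\mathbb E\int\rho|u_t-v_t|\le e^{Ct}\int\rho|u_0-v_0|. \tag{4}$$

**Lemma 6.** With $z$ as above, put $y=z/\theta$ and $\mathcal L=\int\rho\,(y+Ky^p)$, where $K$ is a large constant. Assume one of the following.

(i) $\theta\equiv1$, $b=0$, $\rho$ is any weight, and either $u\equiv1$ or $v\equiv0$.

(ii) $b\ge\theta$ wherever $\delta\le v\le1-\delta$, and for some $\theta_0\in(0,1]$ the pair $(\theta,\rho)$ is
$$\big(\theta_0e^{-\kappa t}\operatorname{sech}(\mu x/2),\ 1\big)\quad\text{or}\quad\big(\theta_0e^{-\kappa t},\ \cosh\mu x\big).$$

Then
$$\operatorname{drift}\mathcal L\le-2\kappa\mathcal L+C\int\rho\,(w*z/\theta)^p. \tag{5}$$
In case (ii) there is $\eta_0\in(0,1]$, independent of $\theta_0$, such that $e^{\kappa t}\mathcal L_t$ is a supermartingale up to the first time that $\mathcal L\ge\eta_0$.

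*Proof.* We claim that, where $z>0$,
$$f(u)-f(v)-b\le-5\kappa z+C_1\theta^{1-p}z^p.$$
Let $c_1=\min\{\delta,(\|f'\|_\infty+5\kappa)^{-1}\}$. If $z\ge c_1\theta$, the last term dominates for large $C_1$. If $z<c_1\theta$ and $v\notin[\delta,1-\delta]$, then $f'\le-5\kappa$ on $[v,u]$. The remaining possibility occurs only in case (ii), where $b\ge\theta\ge(\|f'\|_\infty+5\kappa)z$. This proves the claim.

Apply (2) with weight $\rho/\theta$ and (3) with weight $\rho/\theta^p$. Including the time derivative of $\theta$, we obtain
$$\operatorname{drift}\int\rho y\le-3\kappa\int\rho y+C_1\int\rho y^p,$$
$$\operatorname{drift}\int\rho y^p\le-3\kappa\int\rho y^p+C\int\rho\,(w*z/\theta)^p.$$
Any $K\ge C_1/\kappa$ gives (5).

In case (ii), $w*z/\theta\le(we^{\mu|\cdot|})*y$. Since $\rho\ge1$, the supremum and the $\rho$-integral of this function are both at most $C\mathcal L$. The last term of (5) is thus at most $C\mathcal L^p$, which is below $\kappa\mathcal L$ when $\mathcal L\le\eta_0$. ∎

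**Edges and droplets.** Define the right edge, the left edge and the droplet radius at $y$ by
$$e^{\mu r(u)}=\mu\int e^{\mu x}u,\qquad e^{-\mu l(u)}=\mu\int e^{-\mu x}(1-u),$$
$$e^{-\mu R_y(u)}=\int(1-u)\operatorname{sech}(\mu(x-y))\,dx.$$
Among fronts with a given $M$, the step minimizes the first two integrals. Hence $l\le M\le r$. The *width* is $\operatorname{wd}=r-l$. Directly from the definitions, $R_y$ is $1$-Lipschitz in $y$, and
$$R_y\ge l-y-C,\qquad r\ge y+R_y-C\ \text{ if }R_y\ge C. \tag{6}$$
For the second bound, note that $u$ has mass at least $\frac12$ on a unit interval near $y+R_y-C$.

For any weight, the drift and diffusion coefficients of $\int\rho u_t$ are bounded by $C\int\rho u_t$. The same holds for $1-u_t$. Taking logarithms gives:

**(B)** $r(u_t)$, $l(u_t)$ and $R_y(u_t)$ are Itô processes with uniformly bounded coefficients.

**Tilts.** To *tilt* by an adapted $\beta_t(x)\ge0$ means to replace $dW$ by $dW+(q*\beta_t)\,dt$. This adds the drift $b=\sigma g\,(q*\beta)\ge0$.

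By Girsanov's theorem, tilted solutions are ordinary solutions under a measure $\mathbb Q$. The density $\Lambda_t=d\mathbb P/d\mathbb Q|_{\mathcal F_t}$ is a $\mathbb Q$-martingale with $d\langle\Lambda\rangle_t\le\Lambda_t^2\|\beta_t\|_1^2\,dt$. For deterministic $\beta$, Cauchy–Schwarz gives:

**(T)** An event with probability at least $\frac12$ for the tilted solutions has probability at least $\frac14\exp(-\int\|\beta_t\|_1^2\,dt)$ for the untilted ones.

## 3. Proof of Theorem 1

Write $m_t(u_0)=\mathbb EM(u_t)$. This functional is monotone and commutes with translations. Let $\Delta_t\ge0$ be the smallest number such that
$$l(u)-\Delta_t\le m_s(u)-m_s(H)\le r(u)+\Delta_t \tag{7}$$
for all $s\le t$ and all $u$ with $\|u-H\|_\mu<\infty$. By (B), $\Delta_t\le Ct$.

**Lemma 7.** Let $u_0,v_0$ take values in $[0,1]$ and satisfy $\|(u_0-v_0)_+\|_\mu\le\varepsilon^4$, where $\varepsilon\le\min(1,\sigma)$. Put $\bar\varepsilon=\varepsilon(1+1/\sigma)$.

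(a) The two solutions can be coupled so that, with probability at least $1-C\bar\varepsilon$, $\ \|(u_t-v_t)_+\|_1\le\varepsilon$ for all $t$.

(b) If $|l|,|r|\le A$ at both $u_0$ and $v_0$, then $m_t(u_0)-m_t(v_0)\le C\bar\varepsilon(1+A+\Delta_t)$.

*Proof.* Let $\theta=\varepsilon e^{-\kappa t}\operatorname{sech}(\mu x/2)$. Since $q\ge0$, we have $q*\theta\ge e^{-\mu/2}\theta\int_{-1}^1q$. For large $C_1$, the tilt $\beta=C_1\theta/\sigma$ therefore satisfies Lemma 6(ii) with $\rho=1$.

Let $\tilde v$ start from $v_0$. Tilt it until $\tau=\inf\{t:\mathcal L_t\ge\eta_0\}$, and leave it untilted afterwards. The solution $u$ is not tilted. Property (B) holds for $\tilde v$, because its extra drift is at most $Cg(\tilde v)$. Since $\mathcal L_0\le C\varepsilon^2$,
$$\mathbb P(n\le\tau<\infty)\le C\varepsilon^2e^{-\kappa n},\qquad\|(u_t-\tilde v_t)_+\|_1\le\varepsilon\ \text{ for }t<\tau.$$
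Moreover,
$$\|\Lambda_{s'}-\Lambda_s\|_{L^2(\mathbb Q)}\le C(\varepsilon/\sigma)e^{-\kappa s}\qquad(s\le s'\le\infty).$$
Thus the law of $\tilde v$ is within $C\varepsilon/\sigma$ of the law of $v$ in total variation. This proves (a).

On $\{\tau\le t\}$, the strong Markov property and (7) give
$$\mathbb E[M(u_t)-M(\tilde v_t)\mid\mathcal F_\tau]\le r(u_\tau)-l(\tilde v_\tau)+2\Delta_t.$$
Split according to $\lfloor\tau\rfloor=n$, and use (B) and Cauchy–Schwarz:
$$m_t(u_0)-\mathbb EM(\tilde v_t)\le\varepsilon+C\varepsilon\sum_ne^{-\kappa n/2}(1+n+A+\Delta_t).$$

It remains to remove the tilt. Under $\mathbb Q$, the process $m_{t-s}(\tilde v_s)$ is a martingale. With $s_n=n\wedge t$, it follows that
$$\mathbb EM(\tilde v_t)-m_t(v_0)=\sum_{n\ge1}\mathbb E_{\mathbb Q}\Big[(\Lambda_{s_n}-\Lambda_{s_{n-1}})\big(m_{t-s_n}(\tilde v_{s_n})-m_{t-s_n}(H)\big)\Big].$$
By (7) and (B), the $n$th term is at most $C(\varepsilon/\sigma)e^{-\kappa n}(1+n+A+\Delta_t)$. Summing proves (b). ∎

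Now let $r(u)=-a$ with $a>0$. Apply (b) to the pair $u\vee H$, $H$, for which we may take $\varepsilon^4=e^{-\mu a}/\mu$. With $a=C\log(2+1/\sigma)$ this gives
$$m_s(u)-m_s(H)-r(u)\le a+\tfrac12(1+\Delta_t),\qquad s\le t.$$
By translation, this holds for every $u$. The pair $H$, $u\wedge H$ with $l(u)=a$ gives the corresponding lower bound. Hence $\Delta_t\le a+\frac12(1+\Delta_t)$. Since $\Delta_t$ is finite,
$$\Delta:=\sup_t\Delta_t\le C\log(2+1/\sigma). \tag{8}$$

By comparison,
$$\mathbb E\|u_t-v_t\|_1\le m_t(u_0\vee v_0)-m_t(u_0\wedge v_0). \tag{9}$$
Theorem 1 follows from Lemma 7(b) when $\|u_0-v_0\|_\mu$ is small, and from (7) otherwise. ∎

This section did not use the decay of $q$.

## 4. Tightness of the interface

### 4.1 The noise can create droplets

**Lemma 8.** Given $\eta,L,T,\varepsilon>0$, there is a deterministic, bounded, compactly supported tilt on $[0,T]$ such that
$$\int_{-L}^Lu_0\ge\eta\quad\Longrightarrow\quad\mathbb E\int(1-\tilde u_T)\operatorname{sech}(\mu x)\,dx\le\varepsilon.$$

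*Proof.* We may enlarge $L$. Put $I=[-L-1,L+1]$ and $\beta=B\mathbf 1_I$, and let $\varepsilon'>0$. Test the untilted equation against a cutoff function and use comparison. This gives $t_0\le\min(1,T)$, independent of $B$, such that $\mathbb P(\int_I\tilde u_t<\eta/2)\le\varepsilon'$ for all $t\le t_0$.

For $\zeta\in(0,1)$, apply Itô's formula to $\log(\tilde u+\zeta)$. In case (RD), integrate against the square of a cutoff equal to $1$ on $I$. Dropping the nonnegative tilt gives, in cases (NF) and (RD) respectively,
$$\mathbb E\int_0^{t_0}\frac{w*F(\tilde u_t)(x)}{\tilde u_t(x)+\zeta}\,dt\le C\log\frac2\zeta,\qquad\mathbb E\int_0^{t_0}\!\!\int_I|\partial_x\log(\tilde u_t+\zeta)|^2\le C_L\log\frac2\zeta.$$
Suppose $x\in I$, $\tilde u_t(x)\le\zeta$ and $\int_I\tilde u_t\ge\eta/2$. For small $\zeta$, the two time integrands are then at least positive multiples of $1/\zeta$ and $\log^2(1/\zeta)$ respectively. So we can fix $\zeta$, independent of $B$, such that the time average of $\mathbb P(\tilde u_t(x)\le\zeta)$ over $[0,t_0]$ is at most $2\varepsilon'$ on $I$.

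Testing the tilted equation against a cutoff gives $B\,\mathbb E\int_0^{t_0}\int_Ig(\tilde u)\le C_{L,\sigma}$. Since $g$ is bounded below on $[\zeta,1-\varepsilon']$, for large $B$ there is $t\le t_0$ with $\mathbb E\int_I(1-\tilde u_t)\le4\varepsilon'|I|$. Comparison and (4) now bound the required expectation by $C_T(\varepsilon'|I|+e^{-\mu L})$. Choose first $L$ and then $\varepsilon'$. ∎

### 4.2 Growth and nucleation

We use two conditions, with constants $T,R_*,\alpha>0$, $j\in\mathbb N$ and $0\le a_0<a_3$.

**(G)** If $R_y(u_0)\ge R_*$, then $\mathbb ER_y(u_T)\ge R_y(u_0)+a_3$.

**(N)** If $\mathbb Er(u_T)>r(u_0)+a_0$, then $\mathbb P\big(R_{r(u_0)}(u_{jT})\ge2R_*\big)\ge\alpha$.

The first says that large droplets grow. The second says that a fast edge can create one.

**Lemma 9.** Given $c_0>0$, there are $\varepsilon_0,T_0>0$ with the following property. If, for some $T\ge T_0$,
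$$\frac1T\int_0^T\mathbb P\Big(\int_{-\infty}^{c_0t}(1-H_t)>\varepsilon_0\Big)dt\le\varepsilon_0, \tag{10}$$
then (G) and (N) hold with $a_0=0$, $a_3=1$ and $j=1$. The constants $\varepsilon_0,T_0$ depend on $q$ only through a lower bound for $\int_{-1}^1q$. In particular, (I) implies (G) and (N).

*Proof of (G).* Take $y=0$, and put $R=R_0(u_0)$, $z=1-u$ and $\rho=e^{\mu R}\operatorname{sech}\mu x$. Use Lemma 6(i), noting that $\mathcal L_0\le1+K$.

Call $t$ *good* if $w*z_t\le\delta_1$ on $|x|\le R+c_0t/2$, and *bad* otherwise. For small $\delta_1$, (5) gives
$$\operatorname{drift}\mathcal L\le-\kappa\mathcal L+Ce^{-\mu c_0t/2}$$
at good times. At all times, $\operatorname{drift}\mathcal L\le C\mathcal L$.

Let $\lambda=\min(\kappa,\mu c_0/4)$ and $J_t=\exp\int_0^t(\lambda-C_1\mathbf 1_{s\text{ bad}})\,ds$, with $C_1$ large. Then $\mathbb E[J_T\mathcal L_T]\le C$, with $C$ independent of $T$. Since $\mathcal L_T\ge e^{\mu(R-R_0(u_T))}$, Jensen's inequality gives
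$$\mu\big(\mathbb ER_0(u_T)-R\big)\ge\lambda T-C-C_1\int_0^T\mathbb P(t\text{ bad})\,dt. \tag{11}$$

To estimate the last term, let $u^+$ start from $u_0\vee H$. The definition of $R$, and (4) with weight $(1+e^{-\mu x})^{-1}$, give
$$\int e^{\mu(R-x)}(1-u_0^+)\le1,\qquad\mathbb E\sup_{x\ge0}w*|u_t-u_t^+|(x)\le C_Te^{-\mu R}\quad(t\le T). \tag{12}$$
Apply Lemma 7(a), centred at $R-a$, to $H(\cdot-R+a)$ and $u_0^+$, where $e^{-\mu a}=\varepsilon_0^4$. For $t\ge4a/c_0$ it yields
$$\mathbb P\Big(\int_{-\infty}^{R+3c_0t/4}(1-u_t^+)>2\varepsilon_0\Big)\le C\varepsilon_0+\mathbb P\Big(\int_{-\infty}^{c_0t}(1-H_t)>\varepsilon_0\Big).$$
For $0\le x\le R+c_0t/2$ we have
$$w*z_t(x)\le w*|u_t-u_t^+|(x)+\|w\|_\infty\int_{-\infty}^{R+3c_0t/4}(1-u_t^+)+\int_{c_0t/4}^\infty w.$$
Negative $x$ are treated by reflection. For small $\varepsilon_0$, (10) therefore implies
$$\int_0^T\mathbb P(t\text{ bad})\,dt\le C(\varepsilon_0)+C\varepsilon_0T+C_Te^{-\mu R}.$$
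Insert this in (11). Choose $\varepsilon_0$ small, then $T_0$ large, and then $R_*$ large.

*Proof of (N).* Enlarge $T_0$ so that $(1+K)e^{-2\kappa T_0}\le\frac12$. Suppose $r(u_0)=0$ and $\int_{-2L}^{2L}u_0\le\eta$. Use Lemma 6(i) with $z=u$ and $\rho=e^{\mu x}$. For $t\le T$,
$$\mathbb E\int e^{\mu x}(w*u_t)^p\le C_T\big(e^{-\mu(p-1)L}+\eta e^{\mu L}+e^{-2\mu L}\big).$$
On $x>L$ this follows from $w*u_t\le Ce^{\mu(r(u_t)-x)}$ and (B). On $x<L$ it follows from $(w*u_t)^p\le w*u_t$ and (4) with weight $e^{\mu L}\operatorname{sech}(\mu(x-L))$.

Take $L$ large and then $\eta$ small. Then (5) gives $\mathbb Ee^{\mu r(u_T)}\le1$, so $\mathbb Er(u_T)\le0$. The hypothesis of (N) thus forces $\int_{-2L}^{2L}u_0>\eta$. Lemma 8 and (T) complete the proof. ∎

### 4.3 Droplets fill the region behind the edge

**Lemma 10.** Conditions (G) and (N) imply Theorem 2(a) whenever $\|u_0-H\|_\mu<\infty$. The bounds depend only on $u_0$, $\mu$ and the constants in (B), (G) and (N). The two conditions also imply (I).

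*Proof.* Write $r_n=r(u_{nT})$ and $R_y(n)=R_y(u_{nT})$. Fix $a_0<a_1<a_2<a_3$. By (G) and (B), for small $\lambda>0$ the process $e^{-\lambda(R_y(n)-a_2n)}$ is a supermartingale while $R_y\ge R_*$. Hence, if $R_y(0)\ge2R_*$,
$$\mathbb P\big(\exists n:\ R_y(n)<\tfrac12R_y(0)+a_2n\big)\le e^{-\lambda R_y(0)/2}. \tag{13}$$

Let $V\ge2a_2$ strictly exceed $T$ times the drift bound in (B). Put $\eta=a_2/(2V)$ and
$$P(n,N)=\mathbb P\big(R_{r_n-N}(n)<\eta N\big).$$
We show that $\sup_nP(n,N)=O(N^{-\infty})$, meaning $O(N^{-k})$ for every $k$.

*Three likely events.* Let $\nu=\lfloor N^{1/10}\rfloor$ and $L=\nu^4$. Call $k$ a *seed time* if $R_y(k)\ge\nu$ for some $y$ with $|y-r_k|\le\nu^3$. Uniformly in the initial state, with probability $1-O(N^{-\infty})$ the following hold for all $k\le k'\le2N^3$.

- (E1) $|r_{k'}-r_k|\le V(k'-k)+\nu$.
- (E2) If $|y-r_0|\le N^4$ and $R_y(k)\ge\nu$, then $R_y(k')\ge\frac12R_y(k)+a_2(k'-k)-2$.
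- (E3) If $r_{k+L}-r_k\ge a_1L$, then there is a seed time in $(k,k+2L]$.

Statement (E1) follows from (B). Statement (E2) follows from (13) at integer $y$, a union bound, and the Lipschitz property in $y$.

For (E3), call $i$ *active* if $u_{iT}$ satisfies the hypothesis of (N). Outside probability $O(N^{-\infty})$, the martingale part of $r_{k+L}-r_k$ is at most $(a_1-a_0)L/2$. The window then contains at least $(a_1-a_0)L/(2V)$ active times.

At an active time $i$, (N) and (13) show that $R_{r_i}(i+\nu^2)\ge\nu$ has conditional probability at least $\alpha'=\alpha(1-e^{-\lambda R_*})$. By (E1), such a success makes $i+\nu^2$ a seed time. Use successive active times at least $\nu^2$ apart as trials. There are at least $c'\nu^2$ trials for some $c'>0$, and they all fail with probability at most $(1-\alpha')^{c'\nu^2}$. This proves (E3).

*Consequences.* Work on these events, with $N$ large and $n\le N^3$. If $k$ is a seed time, then (E2) and (6) give
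$$r_{k'}\ge r_k-\nu^3+a_2(k'-k). \tag{14}$$
By (E3), seed times then recur with gaps at most $2L$.

Put $y_*=r_n-N$. We claim:

$(*)$ If $r_{k_0}\le y_*$ for some seed time $k_0\le n$, then $R_{y_*}(n)\ge\eta N$.

Let $k_1$ be the last time in $[k_0,n]$ with $r_{k_1}\le y_*$. By (E1), $y_*-r_{k_1}\le V+\nu$ and $n-k_1\ge(N-\nu)/V$. There is a seed time in $[k_1-2L,k_1]$, and its droplet is centred within $CL$ of $y_*$. By (E2),
$$R_{y_*}(n)\ge a_2(N-\nu)/V-CL\ge\eta N.$$

*Short times.* For the fixed initial front, (6) gives $R_y(0)\ge r_0-y-C$ for all $y$. So $0$ is a seed time when $N$ is large. If $r_0\le y_*$, then $(*)$ applies. Otherwise put $d=r_0-y_*>0$. By (E1), $d+Vn\ge N-\nu$. Applying (E2) at $y_*-2\nu$ gives
$$R_{y_*}(n)\ge d/2+a_2n-3\nu\ge\eta N.$$
Thus $P(n,N)=O(N^{-\infty})$ uniformly for $n\le N^3$.

*Long times.* Start instead from any state with $R_{r_0-N^2}(0)\ge\eta N^2$, and take $n=N^3$. By (E2) and (6), $r_k\ge r_0-N^2+a_2k$. Hence one of the first $N^2$ consecutive windows of length $L$ satisfies the hypothesis of (E3). This produces a seed time $k_0\le N^3/2$. By (14), $r_{k_0}\le y_*$, so $(*)$ applies. The Markov property now gives
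$$P(n,N)\le P(n-N^3,N^2)+O(N^{-\infty})\qquad(n\ge N^3).$$
Iterate this along $N,N^2,N^4,\dots$ until the short-time bound applies. This proves $\sup_nP(n,N)=O(N^{-\infty})$.

*Conclusion.* Let $N_n$ be the largest integer $N\ge1$ with $R_{r_n-N}(n)<\eta N$, or $0$ if there is none. All its moments are bounded uniformly in $n$. For $N>N_n$, the mass of $1-u_{nT}$ on $[r_n-N-1,r_n-N]$ is at most $Ce^{-\mu\eta N}$. With $\mu'=\mu\eta/2$ we obtain
$$\|u_{nT}(\cdot+r_n)-H\|_{\mu'}\le Ce^{\mu'N_n}. \tag{15}$$
So the width with exponent $\mu'$ has bounded moments at the times $nT$, and by (B) at all times. This is Theorem 2(a).

Finally, let $u_0=H$ and apply (13) and (6) with $y$ very negative. They show that $\inf_n(r_n-a_2n)>-\infty$ almost surely. Together with (15) and (B), this gives (I) for every $c_0<a_2/T$. ∎

Lemmas 9 and 10 also show that (I) is equivalent to the finite-time condition (10) holding for some $c_0$.

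## 5. Proof of Theorem 2

Part (a) is proved. Decrease $\mu$ so that (a) holds with exponent $2\mu$, both for $u_t$ and for $H_t$.

### 5.1 A monotone martingale phase

Put $\Gamma=\Delta+\sup_t\mathbb E\operatorname{wd}(H_t)$. The Markov property and (7) give
$$|m_{s+t}(H)-m_s(H)-m_t(H)|\le\Gamma.$$
By Fekete's lemma there is $c_\sigma$ with $|m_t(H)-c_\sigma t|\le\Gamma$ for all $t$.

Consider the functionals
$$u\mapsto\frac1n\int_0^n(m_t(u)-c_\sigma t)\,dt.$$
By (7) and Theorem 1, they are locally bounded and equicontinuous for the separable metric $\|u-v\|_\mu$. A subsequence therefore converges pointwise to a continuous functional $\Theta$. It is monotone, commutes with translations, and satisfies
$$l-2\Gamma\le\Theta\le r+2\Gamma. \tag{16}$$

Since $\mathbb Em_t(u_s)=m_{t+s}(u_0)$, dominated convergence gives $\mathbb E\Theta(u_s)=\Theta(u_0)+c_\sigma s$. Hence
$$\mathcal M_t=\Theta(u_t)-\Theta(u_0)-c_\sigma t$$
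is a martingale.

By (a), (B) and (16), the variables $\mathcal M_{n+1}-\mathcal M_n$ and $\sup_{n\le t\le n+1}|X_t-c_\sigma t-\mathcal M_n|$ have all moments bounded uniformly in $n$. Burkholder's inequality gives
$$\|\mathcal M_{n+k}-\mathcal M_n\|_{L^4}\le C\sqrt k.$$
Part (b) follows by Borel–Cantelli. Condition (I) gives $c_\sigma\ge c_0$.

### 5.2 The invariance principle

Fix an integer $T$. At time $kT$, start an auxiliary solution from the step located at $X_{kT}$. Let $\xi_k$ be its displacement over $[kT,(k+1)T]$, minus $m_T(H)$. By translation invariance, the $\xi_k$ are independent, identically distributed and centred.

The errors $e_k=\mathcal M_{(k+1)T}-\mathcal M_{kT}-\xi_k$ are martingale differences. By (7), (9), (16) and (a), $\|e_k\|_{L^1}\le C$ uniformly in $k$ and $T$. Also $\|e_k\|_{L^4}\le C\sqrt T$. Interpolation gives $\|e_k\|_{L^2}\le CT^{1/3}$. By Doob's inequality,
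$$\Big\|\max_{i\le n}\Big|\mathcal M_{iT}-\sum_{k<i}\xi_k\Big|\Big\|_{L^2}\le CT^{-1/6}\sqrt{nT}. \tag{17}$$

All limit points of $(\operatorname{Var}X_t/t)^{1/2}$ therefore lie within $CT^{-1/6}$ of $(\operatorname{Var}\xi_0/T)^{1/2}$. So both quantities converge, as $t\to\infty$ and $T\to\infty$, to one finite limit $\sqrt{D_\sigma}$. This limit does not depend on $u_0$.

Apply Donsker's theorem to the $\xi_k$ and then let $T\to\infty$ in (17). This proves (c), except for the positivity of $D_\sigma$.

### 5.3 Nondegeneracy

Let $\mathcal K_A=\{u:\|u(\cdot+M(u))-H\|_{2\mu}\le A\}$.

**Lemma 11.** For every $A$ there are $\alpha_A>0$ and $L_A$ such that the following hold for $u_0,v_0\in\mathcal K_A$.

(i) $\mathbb P(\Theta(u_1)\ge\Theta(u_0)+c_\sigma+1)\ge\alpha_A$.

(ii) Put $\Xi_t=\Theta(v_t)-\Theta(u_t)$. If $\Xi_0\ge L_A$, then $\mathbb P(\Xi_1\le\Xi_0-1)\ge\alpha_A$.

*Proof.* Take $M(u_0)=0$. For every tilt and every $L>0$,
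$$\int e^{-\mu x}(1-\tilde u_1)\le e^{-\mu L}\int e^{-2\mu x}(1-u_1)+e^{2\mu L}\int(1-\tilde u_1)\operatorname{sech}\mu x.$$
The first term on the right has mean at most $C_Ae^{-\mu L}$. Given $B$, choose $L$ large and then apply Lemma 8. We obtain a tilt $\beta$, depending only on $A$ and $B$, with $\mathbb P(l(\tilde u_1)\ge B)\ge\frac34$. Now (16) and (T) give (i).

Since $q\to0$ at infinity, $\sigma q*\beta\le1$ outside a bounded interval. Under the same tilt, it follows that
$$\mathbb Ee^{\mu r(\tilde v_1)}\le C\big(e^{\mu r(v_0)}+C_\beta\big),$$
with $C$ independent of $\beta$. If $\Xi_0$ is large enough, then $e^{\mu r(v_0)}\ge C_\beta$. In that case $r(\tilde v_1)\le r(v_0)+C'$ with probability at least $\frac34$, where $C'$ does not depend on $B$.

With probability at least $\frac12$, the tilted pair therefore satisfies $\Xi_1\le\Xi_0+C_A-B$. Take $B=C_A+1$ and use (T). ∎

For large $A$, part (a) gives $\mathbb P(u_n\in\mathcal K_A)\ge\frac12$ for all $n$. By (i), $\mathbb E\mathcal M_n^2\ge\alpha_An/2$. Thus $D_\sigma>0$.

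### 5.4 Synchronization

Let $H^i_t$ start from $H(\cdot-i)$. For fixed $n\ge1$, the process $\Xi^n_k=\Theta(H^n_k)-\Theta(H^0_k)$ is a nonnegative martingale. It converges almost surely to a limit $\Xi^n_\infty$.

By (a) and Fatou's lemma, the two solutions lie simultaneously in $\mathcal K_A$ for infinitely many $k$, with probability tending to $1$ as $A\to\infty$, uniformly in $n$. On that event $\Xi^n_\infty\le L_A$ almost surely. Otherwise Lemma 11(ii) and the conditional Borel–Cantelli lemma would give infinitely many increments of size at least $1$. Hence the family $(\Xi^n_\infty)_n$ is tight.

The solutions $H^i$ are ordered, so
$$\sum_{i=0}^{n-1}\|H^{i+1}_k-H^i_k\|_1=M(H^n_k)-M(H^0_k)\le\Xi^n_k+\operatorname{wd}(H^n_k)+\operatorname{wd}(H^0_k)+4\Gamma.$$
The summands all have the same law. Therefore
$$\limsup_{k\to\infty}\mathbb E\big[\|H^1_k-H^0_k\|_1\wedge1\big]\le\mathbb E\big[1\wedge(\Xi^n_\infty/n)\big]+C/n.$$
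The right side tends to $0$ as $n\to\infty$. By (4), the resulting convergence in probability extends to real times.

Suppose now that $|l(u_0)|,|r(u_0)|\le A$. By comparison and Theorem 1, centred at $\pm n$, the functions $(u_t-H^n_t)_+$ and $(H^{-n}_t-u_t)_+$ have expected $L^1$ norm at most $C_Ae^{-\mu n/4}$ for all $t$. Consequently,
$$\sup_{|l(u_0)|,|r(u_0)|\le A}\mathbb E\big[\|u_t-H_t\|_1\wedge1\big]\to0. \tag{18}$$
This proves (d).

### 5.5 The stationary law

On centred $[0,1]$-valued elements of $H+L^1$, put
$$d(u,v)=\inf_a\|u-v(\cdot-a)\|_1.$$
We have $\|u-v(\cdot-a)\|_1\ge|a|$, and translation is continuous. So $d$ is a metric inducing the $L^1$ topology. It is complete, being the quotient of a complete metric by a group of isometries.

Apply (18) from time $s$, and use (a). The bounded-Lipschitz distance between the law of $U_{s+t}$ and the law of the shape of $H_t$ then tends to $0$ as $t\to\infty$, uniformly in $s$. Thus the laws of $U_t$ are Cauchy, and their limit $\pi_\sigma$ does not depend on $u_0$.

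By (4) the shape process is Feller, so $\pi_\sigma$ is invariant. By Fatou's lemma it inherits the bounds in (a), so it is carried by fronts. Convergence from every front gives uniqueness. This proves (e). ∎

**Proof of Corollary 4.** For $q\equiv1$, Itô's formula verifies the known explicit solution (see [5])
$$u_t(x)=\Big(1+\exp\big(kx-(\tfrac12-a)t-\sigma W_t\big)\Big)^{-1},\qquad k=\sqrt{(1+\sigma^2)/2}.$$
Apply Lemma 7(a) to a far-left translate of this solution and to $H$. This gives (I) for $q\equiv1$.

Realize the noise with covariance $q_1(\cdot/\ell)$ as $W^1(\cdot/\ell)$, where $W^1$ has covariance $q_1$. Gronwall's inequality in $L^2(\operatorname{sech}(\mu x)dx)$, together with the tail bounds from (B), shows that $H_t$ converges in $L^1$ in probability, as $\ell\to\infty$, to the solution driven by $W^1(0)$. The constants $\varepsilon_0,T_0$ of Lemma 9 are uniform in $\ell\ge1$. Hence (10) holds for large $\ell$, and Lemmas 9 and 10 give (I). ∎

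## 6. Proof of Theorem 3

Let $S_t$ be the deterministic flow, and assume $\mu c\le\kappa$.

We first check that $\Phi$ is a front. Testing its equation against $\rho_n=e^{\lambda n}\operatorname{sech}(\lambda(x-n))$ gives $-\int\rho_nf(\Phi)\le C\lambda\int\rho_n\Phi$. Since $-f(\Phi)\ge5\kappa\Phi$ for large $x$, the integrals $\int\rho_n\Phi$ are bounded in $n$ when $\lambda$ is small. The left tail is treated in the same way.

### 6.1 Deterministic estimates

**Barriers.** Put
$$e(u,a)=\int\big(u(x+a)-\Phi(x)\big)_+\cosh(\mu x)\,dx.$$
The function $v=\Phi\big(x-ct-C_2\theta_0(1-e^{-\kappa t})\big)$ solves the deterministic equation with extra drift $C_2\kappa\theta_0e^{-\kappa t}|v_x|$. For large $C_2$, Lemma 6(ii) applies with $\rho=\cosh\mu x$. Writing $z=(u-\Phi)_+$, it gives
$$\int\cosh(\mu x)\big(z/\theta_0+K(z/\theta_0)^p\big)<\eta_0\ \Longrightarrow\ e(S_tu,ct+C_2\theta_0)\le C\theta_0e^{-\kappa t}. \tag{19}$$

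As $a\to\infty$, $e(u,a)\to0$ uniformly over $r(u)\le0$; to see this, split the integral at $x=-a/4$. So there is a fixed $a_+$ with $e(S_tu,ct+a_+)\le Ce^{-\kappa t}$ whenever $r(u)\le0$. Together with mirror symmetry, this yields
$$r(S_tu)\le r(u)+ct+C,\qquad l(S_tu)\ge l(u)+ct-C. \tag{20}$$

**Squeezing.** For all $L,\eta>0$ there are $h,\varepsilon_1\in(0,1)$ such that
$$e(u,0)\le\varepsilon_1,\quad\int_{-L}^L(\Phi-u)_+\ge\eta\ \Longrightarrow\ e(S_tu,ct-h)\le Ce^{-\kappa t}\quad(t\ge1). \tag{21}$$

To prove this, note that $\phi=S_t\Phi-S_t(u\wedge\Phi)\ge0$ satisfies $\phi_t\ge\phi_{xx}-C\phi$ in case (RD), and $\phi_t\ge(\min F')\,w*\phi-\phi$ for Amari's equation. Thus $u'=S_1(u\wedge\Phi)(\cdot+c)$ satisfies $u'\le\Phi$ everywhere. For each $L'$, it also satisfies $u'\le\Phi-\eta'$ on $[-L',L']$, where $\eta'=\eta'(L,\eta,L')>0$.

If $2h\|\Phi'\|_\infty\le\eta'$, then $(u'(\cdot-2h)-\Phi)_+$ vanishes for $|x-2h|\le L'$. Elsewhere it is at most $\Phi(\cdot-2h)-\Phi$. With $\theta_0=h/C_2$, its contribution to the integral in (19) is at most
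$$C\int_{|x|>L'-2}|\Phi'|\cosh(\mu x)\,dx.$$
This is small for large $L'$, uniformly in $h$. By (4), replacing $u\wedge\Phi$ by $u$ contributes at most $C\varepsilon_1/\theta_0^2$. Choose $L'$, then $h$, then $\varepsilon_1$, and apply (19) to $S_1u(\cdot+c-2h)$. This proves (21).

Iterating (21) gives the following statement.

**(S)** Given $A,L,\eta$, there is $T_1$ with this property. If $r(u)\le0$ and $r(S_Tu)\ge cT-A$ for some $T\ge T_1$, then there are $t\le T_1$ and $|a|\le C_A$ with
$$e(S_tu,ct+a)\le\eta,\qquad\int_{-L}^L\big(\Phi-S_tu(\cdot+ct+a)\big)_+\le\eta.$$

Indeed, start with $a=a_+$ and wait a bounded time until $e(S_tu,ct+a)\le\min(\eta,\varepsilon_1)$. If the second inequality fails, (21) lowers $a$ by $h$, and we repeat. After boundedly many failures we would have $r(S_Tu)<cT-A$ for all $T\ge T_1$, contrary to assumption.

**Droplet speed.** There is $C_0$ such that, for every $T$ and a suitable $R_*(T)$,
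$$R_y(u)\ge R_*(T)\ \Longrightarrow\ R_y(S_Tu)\ge R_y(u)+cT-C_0. \tag{22}$$

Use $R,\rho,z,\mathcal L$ from the proof of (G) in Lemma 9. By (4), $w*z_t\le C_T/\rho$. The region $|x|\le R-L$ therefore contributes at most $C_Te^{-\mu(p-1)L}$ to $\int\rho(w*z_t)^p$. By (12) and (20), the region $x\ge R-L$ contributes at most $Ce^{-\mu ct}+C_Te^{\mu(L-R)}$. The same bound holds for $x\le L-R$.

Take $L$ large and then $R$ large. Integrating (5) gives $\mathcal L_T\le Ce^{-\mu cT}$, with $C$ independent of $T$. This is (22).

### 6.2 Estimates uniform in the noise

For $\sigma\le1$ and every weight,
$$\mathbb E\int\rho|u_t-S_tu_0|\le\sigma e^{Ct}\min\Big(\int\rho u_0,\ \int\rho(1-u_0)\Big). \tag{23}$$
To see this, let $\phi=(u_t-S_tu_0,\ \sigma u_t)$, with Euclidean norm $|\phi|$. Its noise coefficient is $O(|\phi|)$. Itô's formula therefore gives $\operatorname{drift}\int\rho|\phi|\le C\int\rho|\phi|$. Repeat with $1-u_t$ in the second component.

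By (23) and (B), for fixed $t$ the differences $r(u_t)-r(S_tu_0)$ and $R_y(u_t)-R_y(S_tu_0)$ tend to $0$ in mean as $\sigma\to0$, uniformly in $u_0$ and $y$.

By (22), there is $R_1$ such that $R_y(u)\ge R_1$ implies $R_y(S_tu)\to\infty$, uniformly in $u$. Choose $L,\eta$ so that $\int_{-L}^L(\Phi-v)_+\le\eta$ implies $R_{-L/2}(v)\ge R_1$. Take $A=C_0+3$ in (S), and fix $T\ge\max(T_1,A/c)$. Put
$$a_0=cT-C_0-2,\qquad a_3=cT-C_0-1,\qquad R_*=R_*(T).$$

For small $\sigma$, (22) gives (G). The hypothesis of (N) implies $r(S_Tu_0)\ge r(u_0)+cT-A$. By (S), the deterministic solution then has a droplet of radius $R_1$, within bounded time and at bounded distance from $r(u_0)$. Hence $R_{r(u_0)}(S_{jT}u_0)\ge2R_*+1$ for a fixed $j$. This gives (N) with $\alpha=\frac12$ for small $\sigma$.

Lemma 10 now proves (I), and shows that the bounds in Theorem 2(a) are uniform in $\sigma$. By (8), $\Gamma\le C\log(1/\sigma)$. This gives the stated bound on $\mathbb EX_t-c_\sigma t$.

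Decrease $\mu$ as in Section 5, and let $u\in\mathcal K_A$. By (20), statement (S) applies to a translate of $u$. The bound (20) with exponent $2\mu$ controls the left tail. So at some time $t\le T_1$, a translate of $S_tu$ is arbitrarily close to $\Phi$ in $\|\cdot\|_\mu$. By (19) and its mirror image, $S_{T_1}u$ is still close in $L^1$ to a translate of $\Phi$.

Since $\pi_\sigma(\mathcal K_A)\to1$ as $A\to\infty$, uniformly in $\sigma$, invariance and (23) give $\pi_\sigma\Rightarrow\delta_\Phi$.

### 6.3 Identification of the constants

Here $\|\cdot\|$ is the $L^2(\mathbb R)$ norm. The equations for $\Phi'$ and $\psi$ show that both lie in every $H^k$.

**Linear stability.** For some $\omega>0$,
$$\|e^{t\mathcal A}v+\langle\psi,v\rangle\Phi'\|\le Ce^{-\omega t}\|v\|. \tag{24}$$
For (RD) this is classical; see [6, §2.1].

For Amari's equation, write $F'(\Phi)=k_1+k_2$, where $\|k_1\|_\infty<1$ and $k_2$ has compact support. The operator $v\mapsto w*(k_2v)$ is compact, so $e^{\mathcal A}$ has essential spectral radius less than $1$.

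Suppose $e^{\mathcal A}v=\zeta v$ with $v\ne0$ and $|\zeta|\ge1$. Then $|v|\le|e^{\mathcal A}v|\le e^{\mathcal A}|v|$. Pairing with $\psi>0$ forces equality. Since $w>0$, the function $v$ has constant complex phase, so $\langle\psi,v\rangle\ne0$. The spectral radius on the invariant subspace $\psi^\perp$ is therefore less than $1$. This proves (24).

**One block.** Set $\epsilon=1/100$ and $T=\sigma^{-1/4}$. Call an event *overwhelming* if its complement has probability $O(\sigma^k)$ for every $k$. Such complements are negligible in the moment computations below, since (B) bounds the relevant moments by powers of $1/\sigma$.

The function $v_t=u_t(\cdot+ct)-\Phi$ satisfies
$$v_t=e^{t\mathcal A}v_0+\int_0^te^{(t-s)\mathcal A}\mathcal N(v_s)\,ds+\sigma\int_0^te^{(t-s)\mathcal A}g(\Phi+v_s)\,dW_s.$$
Here $\mathcal N$ is the Taylor remainder of the drift, and $W$ denotes the translated noise, which has the same law. Smoothing from $L^1$ to $L^2$, by $w$ or by the heat kernel, gives
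$$\|e^{t\mathcal A}(\mathcal N(v)-\mathcal N(v'))\|\le C(1+t^{-1/4})(\|v\|+\|v'\|)\|v-v'\|.$$

Suppose $\|v_0\|\le\sigma^{1-2\epsilon}$ and $\langle\psi,v_0\rangle=0$. Let $v^0$ start from $0$. Overwhelmingly, for all $t\le T$,
$$\|v_t\|\le C\sigma^{1-2\epsilon}\sqrt{1+t},\qquad\|v^0_t-\sigma Z_t\|\le C\sigma^{2-4\epsilon}T^2, \tag{25}$$
$$\|v_t-v^0_t\|\le C\sigma^{1-2\epsilon}e^{-\omega t}+\sigma^{2-5\epsilon}. \tag{26}$$

To prove these bounds, stop at the first violation. Use the moment inequalities for stochastic convolutions [21, Ch. 7] and a union bound over unit intervals, at the cost of a factor $\sigma^{-\epsilon}$. For (25), the nonlinear term is $O(\sigma^{2-4\epsilon}T^2)=o(\sigma)$. The noise term is $O(\sigma^{1-\epsilon}\sqrt{1+t})$, and it differs from $\sigma Z_t$ by $O(\sigma^{2-3\epsilon}T)$. For (26), the nonlinear and noise terms are at most
$$C\sigma^{2-4\epsilon}+C\sigma^{3-7\epsilon}T^{3/2}\qquad\text{and}\qquad C\sigma^{2-3\epsilon}+C\sigma^{3-6\epsilon}T^{1/2}.$$
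Both are $o(\sigma^{2-5\epsilon})$, so no violation occurs.

Near the translates of $\Phi$, the implicit function theorem defines a locally Lipschitz phase $\gamma(u)$ by $\langle u-\Phi(\cdot-\gamma),\psi(\cdot-\gamma)\rangle=0$. Taylor expansion gives
$$\gamma(\Phi+v)=\langle\psi,v\rangle+\tfrac12\langle\psi,\Phi''\rangle\langle\psi,v\rangle^2-\langle\psi,v\rangle\langle\psi',v\rangle+O(\|v\|^3). \tag{27}$$
Let $Y=\gamma(\Phi+v^0_T)$ when (25) holds for $v^0$, and $Y=0$ otherwise.

Write $Z_t=-B_t\Phi'+V_t$, where $B_t=\langle\psi,Z_t\rangle$ is a Brownian motion with variance $D_0t$. By (24), $\mathbb E\|V_t\|^2$ is bounded, and both $\mathbb EQ(V_t)$ and $\mathbb E[B_tV_t]$ converge. Differentiating the profile equation twice and pairing with $\psi$ gives $Q(\Phi')=0$. Hence $\mathbb EQ(Z_t)$ converges, and $c_2$ is well defined.

Duhamel's formula relative to $c\partial_x-1$, with $\partial_x^2$ added in case (RD), bounds the pointwise variance of $Z_t$ by $CT$. Thus $\mathbb E\|Z_t\|_3^3\le CT^{3/2}$. By (25),
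$$\mathbb E\langle\psi,v^0_T\rangle=\int_0^T\mathbb E\langle\psi,\mathcal N(v^0_t)\rangle\,dt=\frac{\sigma^2}2\int_0^T\mathbb EQ(Z_t)\,dt+O(\sigma^{3-6\epsilon}T^{7/2}).$$
The error is $o(\sigma^2T)$. Also $\mathbb E[B_T\langle\psi',Z_T\rangle]=D_0T\langle\psi,\Phi''\rangle+O(1)$. Substituting into (27) gives
$$\mathbb EY=\sigma^2T(c_2+o(1)),\qquad\operatorname{Var}Y=\sigma^2T(D_0+o(1)).$$

**Many blocks.** Start from $\Phi$, and recentre by $\gamma$ after each block. By (24)–(26), the recentred error is overwhelmingly $O(\sigma^{1-\epsilon})$, and it is orthogonal to $\psi$. So the block estimates can be repeated. By (26), the successive phase increments are $cT+Y_k+O(\sigma^{2-5\epsilon})$, where the $Y_k$ are independent copies of $Y$.

Take $n=\lceil\sigma^{-2}\rceil$ and $t_0=nT$. Closeness to $\Phi(\cdot-\gamma)$ implies $l-C\le\gamma\le r+C$. The uniform width bound therefore gives
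$$\Big\|X_{t_0}-ct_0-\sum_{k<n}Y_k\Big\|_{L^2(\mathbb P)}\le C\sigma^{-5\epsilon}.$$
Recall that $|\mathbb EX_{t_0}-c_\sigma t_0|\le C\log(1/\sigma)$ and $t_0\ge\sigma^{-9/4}$. We conclude that $c_\sigma=c+c_2\sigma^2+o(\sigma^2)$, and that
$$\|X_{t_0}-c_\sigma t_0\|_{L^2(\mathbb P)}=(1+o(1))\,\sigma\sqrt{D_0t_0}\asymp\sigma^{-1/8}. \tag{28}$$

**All times.** Uniformly in $s\ge0$, the event $\operatorname{wd}(u_s)\le\sigma^{-\epsilon}$ is overwhelming. On this event, put $a=4\sigma^{-\epsilon}$ and compare $u_s$ with $\Phi(\cdot-X_s\mp a)$ by Lemma 7(a), centred at $X_s\pm a/2$. The initial violations of order have weighted norm at most $C\exp(-\mu\sigma^{-\epsilon})$.

Thus, in one coupling, $X_{s+t_0}-X_s$ is overwhelmingly at most a copy of $X_{t_0}$ plus $a+1$. In another, it is overwhelmingly at least a copy of $X_{t_0}$ minus $a+1$. Subtract $c_\sigma t_0$ and compare positive and negative parts separately. Since $a\ll\sigma^{-1/8}$, formula (28) holds for $X_{s+t_0}-X_s-c_\sigma t_0$, uniformly in $s$.

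By (16), it also holds for $\mathcal M_{s+t_0}-\mathcal M_s$. These increments are orthogonal for $s=0,t_0,2t_0,\dots$. Summing their second moments gives $D_\sigma=\sigma^2(D_0+o(1))$. ∎

## References

1. P. C. Bressloff, M. A. Webber, *Front propagation in stochastic neural fields*, SIAM J. Appl. Dyn. Syst. 11 (2012).
2. E. Lang, *A multiscale analysis of traveling waves in stochastic neural fields*, SIAM J. Appl. Dyn. Syst. 15 (2016). Numbering follows the 2015 arXiv version.
3. J. Krüger, W. Stannat, *Front propagation in stochastic neural fields: a rigorous mathematical framework*, SIAM J. Appl. Dyn. Syst. 13 (2014).
4. J. Inglis, J. MacLaurin, *A general framework for stochastic traveling waves and patterns, with application to neural field equations*, arXiv:1506.08644.
5. C. H. S. Hamster, H. J. Hupkes, *Travelling waves for reaction-diffusion equations forced by translation invariant noise*, arXiv:1906.01844.
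6. C. H. S. Hamster, H. J. Hupkes, *Stability of traveling waves on exponentially long timescales in stochastic reaction-diffusion equations*, arXiv:2003.02044.
7. J. MacLaurin, *Metastability of waves, patterns and oscillations subject to spatially-extended noise*, arXiv:2006.12627.
8. M. van den Bosch, C. H. S. Hamster, H. J. Hupkes, *Conditional speed and shape corrections for travelling wave solutions to stochastically perturbed reaction-diffusion systems*, arXiv:2502.02164.
9. C. Kuehn, J. van Winden, *Synchronization by noise for traveling pulses*, arXiv:2501.13565.
10. A. Etheridge, R. Forien, T. Hughes, S. Penington, *Fluctuations for fully pushed stochastic fronts*, arXiv:2604.00128.
11. R. Tribe, N. Woodward, *Stochastic order methods applied to stochastic travelling waves*, Electron. J. Probab. 16 (2011).
12. C. Mueller, R. Sowers, *Random travelling waves for the KPP equation with noise*, J. Funct. Anal. 128 (1995).
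13. C. Mueller, R. Tribe, *Finite width for a random stationary interface*, Electron. J. Probab. 2 (1997).
14. C. Mueller, L. Mytnik, L. Ryzhik, *The speed of a random front for stochastic reaction-diffusion equations with strong noise*, arXiv:1903.03645.
15. P. C. Fife, J. B. McLeod, *The approach of solutions of nonlinear diffusion equations to travelling front solutions*, Arch. Rational Mech. Anal. 65 (1977).
16. G. B. Ermentrout, J. B. McLeod, *Existence and uniqueness of travelling waves for a neural network*, Proc. Roy. Soc. Edinburgh 123A (1993).
17. M. Hairer, J. C. Mattingly, M. Scheutzow, *Asymptotic coupling and a general form of Harris' theorem with applications to stochastic delay equations*, Probab. Theory Related Fields 149 (2011).
18. T. Kuczek, *The central limit theorem for the right edge of supercritical oriented percolation*, Ann. Probab. 17 (1989).
19. M. I. Gordin, *The central limit theorem for stationary processes*, Soviet Math. Dokl. 10 (1969).
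20. X. Chen, *Existence, uniqueness, and asymptotic stability of traveling waves in nonlocal evolution equations*, Adv. Differential Equations 2 (1997).
21. G. Da Prato, J. Zabczyk, *Stochastic Equations in Infinite Dimensions*, Cambridge University Press, 1992.
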